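\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\p{\partial}
\def\mc{\mathcal}
\def\R{\mathbb R}

\begin{document}

\title[Canonical Decompositions for Unstable Toric Surfaces]
{Canonical Decompositions\\ for Unstable Toric Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the structure of the optimal destabilizing function of
every polarized toric surface. The moment polygon splits into finitely many stable polygons and
finitely many bands fibred by segments, on which the function is affine or is given by an integrable
system of ordinary differential equations. We also prove that the optimal destabilizing function
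of a smooth toric surface need not be piecewise linear.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

A basic problem in K\"ahler geometry is to find, in a given K\"ahler class, a metric which
minimizes the $L^2$-norm of the scalar curvature. Such extremal metrics need not exist. In that case
one expects the manifold to break into canonical pieces, in analogy with the
Harder-Narasimhan filtration of a vector bundle and the geometrization of three-manifolds.

For toric surfaces, the existence theory is well understood. Donaldson \cite{D1}, \cite{D2}
constructed metrics of constant scalar curvature, and Chen, Li and Sheng \cite{CLS} constructed
metrics of prescribed scalar curvature. Chen, Han, Li, Lian and Sheng \cite{CHLLS} treated homogeneous
toric bundles with two-dimensional fibres. The restriction on the dimension was removed after the
work of Chen and Cheng \cite{CC}; see \cite{LLS}. All these results assume stability.
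Here we consider toric surfaces for which stability fails.

A polarized toric surface is given by a Delzant polygon $\Delta\subset\R^2$. We write
$d\mu$ for the Lebesgue measure and $d\sigma$ for the lattice length on $\p\Delta$.
The scalar curvature of an invariant K\"ahler metric is a function $A$ on $\Delta$ given by
the formula of Abreu \cite{A}. By \cite{D1}, it satisfies
\begin{equation}\label{eqn-L}
\mc L_A(u):=\int_{\p\Delta}u\,d\sigma-\int_\Delta Au\,d\mu\geq0
\quad\text{for any convex }u.
\end{equation}

In \cite[Section 7]{D1}, Donaldson proposed that an unstable polygon should split into finitely many
polygons, each of which is stable or is a parallelogram over which the metrics collapse.
Sz\'ekelyhidi \cite{S1} found the object which governs such a splitting. Among all $A$ satisfying
\eqref{eqn-L} there is a unique function $B$ of least $L^2$-norm, and $\Phi=-B$ is convex. Up to an additive
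constant, $\Phi$ minimizes the normalized Futaki invariant, and we call it the
{\it optimal destabilizing function}. He proved that, if $\Phi$ is piecewise linear, then its domains of
linearity are semistable. The piecewise linearity itself was left open.

Our main result describes $\Phi$ with no assumption on its form. A chord
$\Delta\cap\{h=0\}$, with $h$ affine, is called {\it null} if $\mc L_B(h_+)=0$. A {\it band} is the
part of $\Delta$ between two non-crossing chords which join the same two edges. It is {\it fibred} if it is
a union of null chords joining these edges.

\begin{theorem}\label{theorem-1.1}
Let $\Delta\subset\R^2$ be a convex polygon with $d$ edges, and let $d\sigma$ be a positive constant
multiple of the arc length on each edge. Then $\Phi$ is Lipschitz, it is affine along each null chord,
and no two null chords cross. Moreover, $\Delta$ can be cut along null chords into at most
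$4d-5$ polygons $\Omega$, each of one of the following types.
\begin{enumerate}
\item[(I)] $\Phi$ is affine on $\Omega$, and $(\Omega,B)$ is stable.
\item[(II)] $\Omega$ is a fibred band, and $\Phi$ is affine on $\Omega$.
\item[(III)] $\Omega$ is a fibred band between two non-parallel edges. In its interior, $\Phi$ is real
analytic and $D^2\Phi$ has rank one at every point. The chords and the values of $\Phi$ are given by
a solution of the system \eqref{eqn-ODE}.
\end{enumerate}
\end{theorem}

The pieces of type (I) are the closures of the components of the complement of the null chords.
So they are canonical, and so is the fibration of the rest of $\Delta$.
The system \eqref{eqn-ODE} is invariant under dilations and has an algebraic first integral.
Our second result shows that type (III) occurs.

\begin{theorem}\label{theorem-1.2}
For any $\epsilon>0$, there is a smooth polarized toric surface whose polygon $\Delta$ has a piece of
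type {\rm(III)} of area greater than $(1-\epsilon)\mu(\Delta)$. The same holds for all nearby
K\"ahler classes on this surface.
\end{theorem}

\begin{corollary}\label{corollary-1.3}
In every dimension $n\geq2$, there is a smooth polarized toric variety whose optimal destabilizing
function is not piecewise linear. On it, the infimum of the normalized Futaki invariant is not attained by any
piecewise linear convex function, rational or not.
\end{corollary}

Thus the finiteness in Donaldson's picture holds for every toric surface, but the list of
pieces has to be enlarged, and the hypothesis in Sz\'ekelyhidi's theorem can fail.
The precise notion of stability is given in Definition \ref{definition-stable}.
Our results concern the polygon and the function $\Phi$. We make no claim on the convergence
of metrics over the pieces.

We now recall the closest earlier work. For a semistable polygon with $A\geq0$, Donaldson \cite{D1}
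showed that if $\mc L_A$ vanishes on a non-affine convex function, then it vanishes on some $h_+$ with a nonempty crease.
Wang and Zhou \cite{WZ} treated the extremal affine function with no condition on its sign.
Sz\'ekelyhidi \cite{S1} decomposed semistable polygons by cutting along such creases.
Quadrilaterals were studied by Legendre \cite{L}, by Apostolov, Calderbank and Gauduchon \cite{ACG},
and by Sektnan \cite{Se}, who gave a criterion for stability when two edges have measure zero.
Complete extremal metrics for such pairs are studied in \cite{AAS}. Outside the toric setting,
Sz\'ekelyhidi \cite{S2} found ruled surfaces over a curve of genus two whose optimal degenerations are
only limits of test configurations. Optimal destabilizing rays on general K\"ahler
manifolds were constructed by Xia \cite{X}. See \cite{LSY} for recent work on K-unstable toric varieties.

There are two difficulties. The first is that $B$ may change sign. Donaldson's argument excludes
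vertices of the graph of $\Phi$ where $B>0$, and gives no information elsewhere. We show that
a vertex in $\{B\leq0\}$ is joined to $\p\Delta$ by two segments on which $\Phi$ is affine. The triangle
between them gives a lower bound of $\Phi$ at the vertex, and the region next to it gives an upper bound.
The two constants agree, and the case of equality leads to a contradiction.

The second difficulty is that the null chords joining two given edges could a priori be indexed
by any compact set, for example a Cantor set. We attach to each such chord a decreasing function $\Lambda$ of the
tangent plane of $B$. It is nonnegative for the tangent plane on one side and nonpositive for the one on the other
side, while the concavity of $B$ orders these two values in the opposite way. It follows that
a band which contains three null chords is fibred.

We close with an outline. Section \ref{sec-2} contains definitions and basic facts.
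In Section \ref{sec-3}, we exclude interior vertices. In Section \ref{sec-4}, we study null chords and
the pieces of type (I). Bands are analyzed in Section \ref{sec-5}. In Section \ref{sec-6},
we construct a band of type (III) and show that it persists under perturbations.
The results stated above are proved in Section \ref{sec-7}.

\section{Preliminaries}\label{sec-2}

In this section, we fix the notion of stability, recall the optimal destabilizing function, and
collect some facts on convex functions.

\subsection{Stability}

Throughout, $\Delta$ is a compact convex polygon with interior $\Delta^\circ$, and $d\sigma\neq0$ is a nonnegative
constant multiple of the arc length on each edge. We say that $d\sigma$ is {\it positive} if all these constants
are positive. A convex polygon $\Omega\subset\Delta$ always carries the restriction of $d\sigma$, so
its sides which meet $\Delta^\circ$ have measure zero. The corresponding functional \eqref{eqn-L}
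is denoted by $\mc L_{A,\Omega}$.

Let $\mc C$ be the set of lower semicontinuous convex functions $u:\Delta\to(-\infty,\infty]$ which are
integrable with respect to $d\mu$ and $d\sigma$. Such a function is determined by its values on $\Delta^\circ$.

\begin{definition}\label{definition-stable}
Let $A\in L^1(\Delta)$. The pair $(\Delta,A)$ is {\it semistable} if $\mc L_A(u)\geq0$ for any Lipschitz convex
function $u$. A function $u\in\mc C$ is {\it null} if $Au\in L^1$ and $\mc L_A(u)=0$.
A semistable pair is {\it stable} if all its null functions are affine.
\end{definition}

Let $(\Delta,A)$ be semistable. Then $\mc L_A$ vanishes on affine functions. Also, $\mc L_A(u)\geq0$ for
any $u\in\mc C$ with $Au\in L^1$, since $u$ is an increasing limit of Lipschitz convex functions.
A {\it chord} is a segment $\Delta\cap\{h=0\}$ which meets $\Delta^\circ$, where $h$ is affine.
It is null if $h_+=\max\{h,0\}$ is null. This does not depend on the sign of $h$.
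Two distinct chords {\it cross} if they meet in $\Delta^\circ$.

\begin{lemma}\label{lemma-cut}
If a semistable pair $(\Delta,A)$ is cut along finitely many non-crossing null chords, then
$(\Omega,A)$ is semistable for each piece $\Omega$.
\end{lemma}

\begin{proof}
Let $h_+$ be null and $g$ be a Lipschitz convex function on $\R^2$. For $\epsilon>0$, we have
$\mc L_A((h+\epsilon g)_+-h_+)\geq0$. Dividing by $\epsilon$ and letting $\epsilon\to0$, we get
$\mc L_{A,\Delta\cap\{h\geq0\}}(g)\geq0$. Each of the other chords is null for the piece which contains it,
and we conclude by induction.
\end{proof}

\subsection{The Optimal Destabilizing Function}

For $u\in\mc C\cap L^2$, set
$$\mc E(u)=\int_{\p\Delta}u\,d\sigma+\frac12\int_\Delta u^2\,d\mu .$$
The following result is essentially in \cite{S1}. We recall the proof, which is used again in Section \ref{sec-6}.

\begin{lemma}\label{lemma-Phi}
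The functional $\mc E$ has a unique minimizer $\Phi$. It is the only function in $\mc C\cap L^2$ such that,
with $B=-\Phi$, the pair $(\Delta,B)$ is semistable and $\Phi$ is null.
\end{lemma}

\begin{proof}
A convex function satisfies $\inf u\geq-N\|u\|_{L^2}$, where $N$ depends only on bounds for the diameter and
the inradius of $\Delta$. So a minimizing sequence $u_k$ is bounded in $L^2$ and bounded below.
A subsequence converges locally uniformly in $\Delta^\circ$. The lower semicontinuous extension $\Phi$ of the limit
satisfies $\Phi\leq\liminf u_k$ on $\p\Delta$, by convexity along segments to an interior point. By Fatou's lemma,
$\Phi$ is a minimizer. The other assertions follow from the identity
$$\mc E(u)-\mc E(\Phi)=\mc L_B(u)-\mc L_B(\Phi)+\tfrac12\|u-\Phi\|^2_{L^2},$$
since $\mc C\cap L^2$ is a convex cone.
\end{proof}

\begin{remark}\label{remark-Futaki}
If $A\in L^2$ and $(\Delta,A)$ is semistable, then $\mc L_A(\Phi)\geq0$ gives
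$\|A\|_{L^2}^2\geq\|B\|_{L^2}^2+\|A-B\|_{L^2}^2$. Next, let $\bar A=\sigma(\p\Delta)/\mu(\Delta)$. Then,
$$\mc L_{\bar A}(u)=\mc L_B(u)-\int_\Delta(\Phi+\bar A)u\,d\mu\geq-\|\Phi+\bar A\|_{L^2}\|u\|_{L^2}.$$
So, if $\Phi$ is not constant, the normalized Futaki invariant $\mc L_{\bar A}(u)/\|u\|_{L^2}$ attains its infimum
exactly at the positive multiples of $\Phi+\bar A$. This remark and Lemma \ref{lemma-Phi} hold in any dimension.
\end{remark}

\subsection{Flats}

Let $u\in\mc C$. For $\eta\in\R^2$, let $l_\eta$ be the largest affine function with gradient $\eta$ such that
$l_\eta\leq u$. We call $F(\eta)=\{u=l_\eta\}$ a {\it flat} of $u$. It is nonempty, compact and convex, and
$\{\eta:F(\eta)\subset O\}$ is open for any open set $O$. We will use the following facts.
\begin{enumerate}
\item[(F1)] If $u$ is affine on a segment and a flat contains an interior point of the segment, then it contains
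the whole segment.
\item[(F2)] If $v\in\Delta^\circ$ is an extreme point of a flat, then $v$ is a limit of points $v'$ such that
$\{v'\}$ is a flat. This is Straszewicz's theorem \cite[Theorem 18.6]{R}, applied to the epigraph.
\item[(F3)] If $v\in\Delta^\circ$ and $\mu(Z)=0$, then the subdifferential $\p u(v)$ is the convex hull
of the limits of $Du(z_j)$, where $z_j\to v$ and $z_j\notin Z$. See \cite[Theorem 2.5.1]{C}.
\end{enumerate}
For a Borel set $Y\subset\R^2$, we denote by $W(Y)$ the set of points of $\Delta^\circ$ at which $u$ is
differentiable with $Du\in Y$.

\section{Flats of Null Functions}\label{sec-3}

In this section, we prove that the graph of $\Phi$ has no extreme points over $\Delta^\circ$. We need this
in a slightly more general form.

\begin{theorem}\label{theorem-flat}
Suppose that $-B\in\mc C$, that $(\Delta,B)$ is semistable, and that $u$ is a null function
such that $B$ is affine on each flat of $u$. Then all extreme points of the flats of $u$ lie on $\p\Delta$.
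\end{theorem}

We keep these assumptions in the whole section. Since $\int_\Delta B\,d\mu=\sigma(\p\Delta)>0$, we have $\sup B>0$.
As $B$ is concave, $\{B=0\}$ has measure zero.

\subsection{A Localization Lemma}

\begin{lemma}\label{lemma-local}
Let $Y$ be a Borel set and $h$ be a Lipschitz convex function such that $h\leq0$ on $F(\eta)\cap\p\Delta$ for any
$\eta\in Y$. Then, $\int_{W(Y)}Bh\,d\mu\leq0$.
\end{lemma}

\begin{proof}
By inner regularity, we may assume that $Y$ is compact. Fix $\delta>0$ and set $Z=\p\Delta\cap\{h\geq\delta\}$.
The function $u(z)-l_\eta(z)$ is lower semicontinuous in $(z,\eta)$ and positive on $Z\times Y$. So it has a positive
lower bound on $Z\times Y'$, for some neighborhood $Y'$ of $Y$. Let $\chi\geq0$ be continuous with compact
support in $Y'$, and set
$$u_\epsilon=\sup_{\eta}\big\{l_\eta+\epsilon\chi(\eta)(h-\delta)\big\}.$$
For small $\epsilon>0$, this is a convex function which differs from $u$ by $O(\epsilon)$, and $u_\epsilon\leq u$ on $\p\Delta$.
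Hence $\mc L_B(u_\epsilon)\geq0=\mc L_B(u)$ gives $\int_\Delta B(u_\epsilon-u)\,d\mu\leq0$.
At an interior point where $u$ is differentiable, the gradients $\eta$ which almost attain the supremum tend to $Du$, so
$(u_\epsilon-u)/\epsilon\to\chi(Du)(h-\delta)$. Therefore, $\int_\Delta B\chi(Du)(h-\delta)\,d\mu\leq0$.
Now let $\chi$ decrease to the characteristic function of $Y$, and then let $\delta\to0$.
\end{proof}

The first part of the next lemma is the argument of Donaldson \cite{D1}.

\begin{lemma}\label{lemma-sign}
{\rm(1)} If $v\in\Delta^\circ$ is an extreme point of a flat, then $B(v)\leq0$.

{\rm(2)} For almost every $z$, the flat $F(Du(z))$ contains a point of $\p\Delta$ at which $B>0$.
\end{lemma}

\begin{proof}
(1) By (F2), we may assume that $F(\eta)=\{v\}$. For small $\delta>0$, the function $u_\delta=\max\{u,l_\eta+\delta\}$ differs
from $u$ only near $v$. So $\int B(u_\delta-u)\,d\mu\leq0$, and $B(v)\leq0$.

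(2) Let $Y=\{\eta:B\leq0\text{ on }F(\eta)\}$. This is a Borel set, since $B$ is upper semicontinuous.
Lemma \ref{lemma-local} with $h=-1$ gives $\int_{W(Y)}B\,d\mu\geq0$, and hence $\mu(W(Y))=0$.
Any other flat has an extreme point at which $B>0$. By (1), this point lies on $\p\Delta$.
\end{proof}

\subsection{An Upper Bound of Heights}

The following is a variant of the classical bound for the position of the centroid of a convex set.

\begin{lemma}\label{lemma-height}
Let $(x,y)$ be affine coordinates and $y_1>0$. Let $W\subset\Delta\cap\{y\geq0\}$ be either
\begin{enumerate}
\item[(a)] a compact convex set of positive area which meets $\{y\geq y_1\}$ and satisfies $\int_WBy\,d\mu\geq0$, or
\item[(b)] the union of the flats which meet a closed disk $U\subset\Delta^\circ\cap\{y\geq y_1\}$.
\end{enumerate}
If $B\leq b-cy$ on $W$, with $b\geq0$, then $cy_1\leq2b$.
\end{lemma}

\begin{proof}
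In case (b), the set $W$ is compact and agrees with $W(\p u(U))$ up to a set of measure zero. So
$\int_WBy\,d\mu\geq0$ holds also in this case, by Lemma \ref{lemma-local} with $h=-y$.

Let $\omega(y)$ be the length of the slice $W_y$ at height $y$. We claim that $g(y)=\omega(y)/(y_1-y)$ is nondecreasing on
$[0,y_1)$. In case (a), this follows from convexity. In case (b), for $z\in W_y$, let $z^*$ be the leftmost
point at height $y_1$ which lies with $z$ in one of the given flats. If $z_1$ is to the left of $z_2$, then
$z_1^*$ is not to the right of $z_2^*$. Otherwise, $[z_1,z_1^*]$ and $[z_2,z_2^*]$ would meet at an interior point, and
by (F1) the flat containing the first segment would contain $z_2^*$. Hence, for $0<\lambda<1$, the map
$z\mapsto(1-\lambda)z+\lambda z^*$ sends $W_y$ into $W_{(1-\lambda)y+\lambda y_1}$ and multiplies distances by at least $1-\lambda$.
This proves the claim.

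Suppose that $cy_1>2b$. The function $\varphi(y)=y(b-cy)$ is nonnegative on $[0,y_0]$ and negative on $(y_0,\infty)$, where
$y_0=b/c<y_1$. If $g(y_0)=0$, then $\omega=0$ on $[0,y_0]$ and $\int\varphi\omega\,dy<0$. If $g(y_0)>0$, then
$$\int_0^\infty\varphi\omega\,dy\leq g(y_0)\int_0^{y_1}\varphi(y)(y_1-y)\,dy=\frac{g(y_0)y_1^3}{12}(2b-cy_1)<0.$$
Both cases contradict $\int_WBy\,d\mu\geq0$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem-flat}}

Suppose that the theorem fails. By (F2), there is a flat $F(\eta_0)=\{v\}$ with $v\in\Delta^\circ$. Then
$B(v)\leq0$, and $v$ is not an interior point of any segment on which $u$ is affine.

We call $r\in\p\Delta$ a {\it foot}, and $[v,r]$ a {\it leg}, if $v$ and $r$ lie in a common flat. A foot $r$ is {\it good} if $B(r)\geq0$.
We say that a flat {\it crosses} a leg if its interior meets the leg. Such a flat contains the leg by (F1). It is the
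only flat which does so, because $u$ is differentiable in its interior. Also by (F1), if a segment in a flat meets a leg
transversally at a point of $\Delta^\circ$ which is interior to the segment, then the flat crosses the leg.

\medskip
{\it Step 1: The choice of two legs.} We claim that there are good feet $p$ and $q$, not collinear with $v$, with the following property.
Here $S$ is the closed convex sector with vertex $v$ spanned by $p$ and $q$.
\begin{enumerate}
\item[$(*)$] If a flat $F$ crosses $[v,r]$, with $r\in\{p,q\}$, then $F\cap S\cap\p\Delta=\{r\}$.
\end{enumerate}

Let $m\geq B$ be affine with $m(v)=B(v)$. It is not constant, since $\sup B>0$. The directions from $v$ to the good feet lie in the closed half circle
$J$ of directions in which $m$ does not decrease. A foot whose direction lies in $J$ between those of two good feet $r_1,r_2$ is good.
Indeed, $B$ is affine on its leg, and the leg contains a point other than $v$ at which $B\geq0$. This point is on $[r_1,r_2]$ if
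$v\notin[r_1,r_2]$. Otherwise, it is in the triangle spanned by $r_1$, $r_2$ and a point where $B>0$.

By (F3) and Lemma \ref{lemma-sign}(2), $\eta_0$ is a convex combination, with positive weights, of distinct
$\eta_1,\dots,\eta_k\in\p u(v)$ such that each $F_i=F(\eta_i)$ contains a good foot. We have $\bigcap F_i=F(\eta_0)=\{v\}$, so $k\geq2$.
Let $J_i\subset J$ be the closed arc spanned by the good feet in $F_i$. Then $F_i$ contains an initial segment of
each ray from $v$ with direction in $J_i$.

Suppose that the arcs $J_i$ have a common direction. The corresponding initial segment lies in $F_1\cap F_2$, hence not in the
interior of $F_1$. So this direction is an end point of $J_1$ and is the direction of a leg. By (F1), this leg lies in
each $F_i$, which is impossible. Therefore two of the arcs, say $J_1$ and $J_2$, are disjoint. Let $p\in F_1$ and $q\in F_2$ be the good feet
at the ends of $J_1$ and $J_2$ which face each other. If $v\notin[p,q]$, then all feet in $S$ are good, and $(*)$ follows.

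Suppose that $v\in[p,q]$. Then $p$ and $q$ are the only good feet in $F_1$ and $F_2$, and $B=0$ on $[p,q]$ by concavity.
By Lemma \ref{lemma-sign}(1), $B\leq0$ on $F_1\cup F_2$. Also, $B<0$ on one side of the chord $[p,q]$.
By Lemma \ref{lemma-sign}(2), some flat contains a point of $\Delta^\circ$ on this side and a point at which $B>0$.
This flat crosses one of the two legs, so it is $F_1$ or $F_2$. This is a contradiction, and the claim is proved.

We may assume that $B(p)\geq B(q)=:b\geq0$. Choose affine coordinates $(x,y)$ with
$$q=(0,0),\qquad v=(0,1),\qquad p=(-1,0),$$
and let $T$ be the triangle $pqv$. Since $v\in\Delta^\circ$ and $p,q\in\p\Delta$, convexity gives
\begin{equation}\label{eqn-sector}
\Delta\cap\{y<0\}\subset S^\circ,\qquad \p\Delta\cap S\subset\{y\leq0\}.
\end{equation}

\medskip
{\it Step 2: Flats which cross a leg.} Suppose that $F$ crosses $[v,r]$, with $r\in\{p,q\}$, and set $D=F\cap S$. We claim that
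\begin{equation}\label{eqn-cap}
D\subset T,\qquad \int_DBy\,d\mu\leq0.
\end{equation}
By $(*)$ and (F1), $F$ meets the other leg only at $v$. So $D$ is the part of $F$ on one side of $[v,r]$, and its extreme points other than $r$
are extreme points of $F$ in $\Delta^\circ$. At these points $B\leq0$. Let $m_F$ be the affine function which equals $B$ on $F$. Then
$m_F\geq B$ on $\Delta$. Hence $m_F\not\equiv0$ and $m_F(p),m_F(q)\geq0\geq m_F(v)$. It follows that $m_F>0$ on $S^\circ\cap\{y<0\}$.
This proves $D\subset T$, and also $B\geq B(v)$ on $D$.

If $B(r)=0$, then $B\leq0$ on $D$ and \eqref{eqn-cap} holds. Suppose that $B(r)>0$. Then $r$ is isolated among the extreme points of $D$. So $D$ has two sides
$[r,v]$ and $[r,e]$ at $r$. Use polar coordinates $(\varrho,\theta)$ centered at $r$, and let $e(\theta)$ be the point at which a ray leaves $D$,
at distance $\varrho(\theta)$. Then,
\begin{equation}\label{eqn-polar}
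\int_0^{\varrho(\theta)}B\varrho^2\,d\varrho=\frac{\varrho(\theta)^3}{12}\big(B(r)+3B(e(\theta))\big).
\end{equation}
Let $h$ be affine, vanish at $r$ and at a point $e(\theta)$ close to $e$, and be positive at $e$. By $(*)$, $h_+=0$ on $F\cap\p\Delta$. So
$\int_FBh_+\,d\mu\leq0$ by Lemma \ref{lemma-local}. Letting $e(\theta)\to e$ and using \eqref{eqn-polar}, we get $B(r)+3B(e)\leq0$.
Since $B(v)\leq B(e)$, we have $B\leq-B(r)/3$ on $[e,v]$. Each ray in $D$ from $r$ meets $[e,v]$, and $B$ decreases along it.
So \eqref{eqn-polar} is nonpositive for all $\theta$. As $y\geq0$ on $D$ and $y(r)=0$, this proves \eqref{eqn-cap}.

A flat which meets both $S^\circ$ and $\Delta\setminus S$ crosses one of the two legs. By \eqref{eqn-sector} and \eqref{eqn-cap}, we conclude that
\begin{equation}\label{eqn-above}
\text{any flat which is not contained in $S$ lies in }\{y\geq0\}.
\end{equation}

\medskip
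{\it Step 3: A lower bound of $-B(v)$.} Let $Y=\{\eta:F(\eta)\subset S\}$. By \eqref{eqn-sector}, Lemma \ref{lemma-local} applies to $Y$ and
$h=y_+$. Up to a set of measure zero, $\Delta\cap S$ is the disjoint union of $W(Y)$ and at most two sets $D$ as in Step 2. Hence
$\int_TBy\,d\mu\leq0$. On $T$, the concave function $B$ is not less than the affine function with the same values at the vertices. Thus,
\begin{equation}\label{eqn-lower}
0\geq\int_TBy\,d\mu\geq\frac{\mu(T)}{12}\big(B(p)+B(q)+2B(v)\big).
\end{equation}

\medskip
{\it Step 4: An upper bound of $-B(v)$.} Set $c=b-B(v)$. A supporting affine function of $B$ at the midpoint of $[q,v]$ gives
$$B\leq b-cy-\kappa x\quad\text{on }\Delta,$$
where $\kappa\geq B(p)-b\geq0$. We claim that $c\leq2b$.

Suppose first that a flat $F$ crosses $[v,q]$. By \eqref{eqn-above} and Lemma \ref{lemma-local}, $\int_FBy\,d\mu\geq0$. By \eqref{eqn-cap},
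Lemma \ref{lemma-height}(a) applies to $F\cap\{x\geq0\}$ with $y_1=1$, and the claim follows.

Suppose next that no flat crosses $[v,q]$. Fix a small $\delta>0$ and take a disk
$U\subset\Delta^\circ\cap\{0<x<\epsilon,\ 1-2\delta<y<1-\delta\}$. Let $W$ be the union of the flats which meet $U$.
By \eqref{eqn-above}, $W\subset\{y\geq0\}$. A segment in a flat from $U$ to $\{x<0\}$ can meet $\{x=0\}$ only above $v$.
Hence $x\geq-N\epsilon/\delta$ on $W$, where $N$ is the diameter of $\Delta$. Lemma \ref{lemma-height}(b) gives
$c(1-2\delta)\leq2(b+\kappa N\epsilon/\delta)$. Letting $\epsilon\to0$ and then $\delta\to0$, we obtain the claim.

\medskip
{\it Step 5: The case of equality.} By Step 4, $-B(v)\leq b$. So equality holds throughout \eqref{eqn-lower}, and $B=b(1-2y)$ on $T$.
By concavity, $B\leq b(1-2y)$ on $\Delta$, and hence $b>0$. Since $v\in\Delta^\circ$, there is a disk
$U\subset\Delta^\circ\cap\{y\geq y_1\}$ with $y_1>1$. By \eqref{eqn-above} and Lemma \ref{lemma-height}(b), we get $2by_1\leq2b$.
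This contradiction proves the theorem. \qed

\section{Null Chords and Stable Pieces}\label{sec-4}

In this section, we derive the basic properties of null chords, and we show that a piece which contains none is stable.

\begin{lemma}\label{lemma-crease}
Under the assumptions of Theorem \ref{theorem-flat}, any chord contained in the boundary of a flat of $u$ is null.
Each point of $\Delta^\circ$ lies on a null chord or in the interior of a flat.
\end{lemma}

\begin{proof}
Suppose that $\Delta\cap\{h=0\}\subset F(\eta)\subset\{h\leq0\}$, and set
$$g_\epsilon=\min\{(u-l_\eta)/\epsilon,\,h_+\}.$$
The function $u-l_\eta-\epsilon g_\epsilon$ is nonnegative, vanishes on the chord and is convex on each side of it. So it is convex, and
$\mc L_B(g_\epsilon)\leq0$. As $\epsilon\to0$, $g_\epsilon$ increases to $h_+$. Hence $\mc L_B(h_+)=0$. The second assertion now follows from
Theorem \ref{theorem-flat}.
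\end{proof}

In the rest of this section and in Section \ref{sec-5}, we assume that $d\sigma$ is positive and $B=-\Phi$.

\begin{lemma}\label{lemma-chords}
The function $\Phi$ is finite and affine on each null chord, and is locally affine off the union of the null chords.
No two null chords cross, and the set of null chords is compact.
\end{lemma}

\begin{proof}
If $g$ is null, then $\Phi+g$ is null and $\Phi$ is affine on its flats. So Theorem \ref{theorem-flat} applies to $\Phi+g$.
Let $\gamma=\Delta\cap\{h=0\}$ be null, $z\in\gamma\cap\Delta^\circ$ and $\eta\in\p\Phi(z)$, and let $F(\eta)$ be the flat of $\Phi$.
Then $F(\eta)\cap\gamma$ is the flat of $\Phi+h_+$ with gradient $\eta+\frac12Dh$. Hence $\gamma\subset F(\eta)$.
If a second null chord $\Delta\cap\{h'=0\}$ passed through $z$, then $\{z\}$ would be a flat of $\Phi+h_++h'_+$, which is impossible.

Let $\Omega$ be the part of $\Delta$ on one side of $\gamma$, and $w$ be the largest distance from its points to the line of $\gamma$.
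If $c_0>0$ is the least density of $d\sigma$, then Lemma \ref{lemma-cut} gives
$$c_0\operatorname{diam}\Omega\leq\sigma(\Omega\cap\p\Delta)=\int_\Omega B\,d\mu\leq(\sup B)\,w\operatorname{diam}\Omega.$$
So null chords cannot degenerate into $\p\Delta$. Since $\mc L_B(h_+)$ is continuous in $h$, they form a compact set.
The remaining assertion follows from Lemma \ref{lemma-crease}.
\end{proof}

\begin{theorem}\label{theorem-stable}
Let $\Omega$ be one of the pieces obtained by cutting $\Delta$ along finitely many null chords. Suppose that no null chord of $\Delta$ meets
$\Omega^\circ$. Then $B$ is affine on $\Omega$, and $(\Omega,B)$ is stable.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma-chords}, $B$ agrees on $\Omega$ with an affine function $m$. Then $B\leq m$ on $\Delta$.
Note that $B$ is positive somewhere on any polygon on which it is semistable, since its integral there is nonnegative and $\mu(\{B=0\})=0$.
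Also, $d\sigma\neq0$ on $\Omega$, for otherwise $\int_\Omega m^2\,d\mu=-\mc L_{B,\Omega}(m)=0$.

Suppose that $(\Omega,B)$ is not stable. By Lemma \ref{lemma-crease}, applied on $\Omega$, it has a null chord $[v,p]$.
If $v,p\in\p\Delta$, then each of the other pieces lies on one side of $[v,p]$, and $[v,p]$ is null for $\Delta$ by Lemma \ref{lemma-cut}.
So we may assume that $v$ is an interior point of one of the cuts $\gamma$.

Let $\Omega_1,\Omega_2$ be the parts into which $[v,p]$ divides $\Omega$, and $\Omega_3$ be the part of $\Delta$ on the other side of $\gamma$.
All three are semistable. Testing on $\Omega_1$ with functions $h_+$ supported near the corner $v$, we get $B(v)\leq0$.
The convex set $\{B>0\}$ meets each $\Omega_i$, so it meets $[v,p]$ and $\gamma$. Hence $B(p)>0$, and $B(q)>0$ at an end point $q$ of $\gamma$.
In particular, $p$ is not an interior point of a cut, so $p\in\p\Delta$. We may assume that $q\in\Omega_1$.

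Let $T$ be the triangle $pqv$, and $y$ be the affine function with $y(p)=y(q)=0$ and $y(v)=1$. Set $b=\min\{B(p),B(q)\}$ and $c=b-B(v)$.
From $\mc L_{B,\Omega_1}(y_+)\geq0$ we obtain \eqref{eqn-lower}. By \eqref{eqn-sector}, $\Omega_2$ and $\Omega_3$ lie in $\{y\geq0\}$, so
$$\int_{\Omega_i}By\,d\mu=\int_{\Omega_i\cap\p\Delta}y\,d\sigma\geq0\quad\text{for }i=2,3.$$
We have $m\leq b-cy$ on $\Omega_2$ if $b=B(p)$, and on $\Omega_3$ if $b=B(q)$. By Lemma \ref{lemma-height}(a), $c\leq2b$.
So equality holds in \eqref{eqn-lower}, and $m=b(1-2y)$. But $\Omega_3$ contains the other end point of $\gamma$, at which $y>1$.
This contradicts Lemma \ref{lemma-height}(a).
\end{proof}

\section{Bands between Two Edges}\label{sec-5}

In this section, we determine $\Phi$ between null chords which join the same two edges.

\begin{theorem}\label{theorem-band}
Let $R$ be a band bounded by two null chords. If a null chord meets $R^\circ$, then $R$ is of type {\rm(II)} or {\rm(III)},
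and $\Phi$ is Lipschitz on $R$.
\end{theorem}

\subsection{One-Sided Tangent Functions}\label{sec-5.1}

By Lemma \ref{lemma-chords}, the null chords in $R$ form a compact, totally ordered family. The band between two consecutive members will be called a {\it gap}.
Let $\gamma$ be a null chord in $R$, and choose a side of $\gamma$ on which $R$ continues. We define an affine function $l$ with
$l\geq B$ on $\Delta$ and $l=B$ on $\gamma$, called a {\it tangent function} from this side.

If there is a gap next to $\gamma$ on this side, then $B$ is affine on the gap, and we let $l=B$ there.

Otherwise, there are null chords $\gamma_j\to\gamma$ on this side. Let $R_j$ be the band between $\gamma$ and $\gamma_j$, and $\delta_j$ be
the sum of the distances between corresponding end points. Let $l_j$ be a supporting affine function of $B$ at the midpoint of $\gamma_j$.
After passing to a subsequence, $l_j\to l$. If $z_j$ and $z$ are corresponding end points, then
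$$(l-B)(z_j)=(l-l_j)(z_j)\leq(l-l_j)(z_j)-(l-l_j)(z)=o(\delta_j).$$
Since $l-B$ is convex, nonnegative and zero on $\gamma$, we get
\begin{equation}\label{eqn-tangent}
\sup_{R_j}|B-l|=o(\delta_j).
\end{equation}

\begin{lemma}\label{lemma-parallel}
If the two edges are parallel, then $R$ is of type {\rm(II)}.
\end{lemma}

\begin{proof}
Let the edges lie on $\{y=0\}$ and $\{y=1\}$. For a band $R'=\{x_1(y)\leq x\leq x_2(y)\}$, set $h_*=x-(x_1+x_2)/2$.
Its integral over each of the two horizontal sides is zero. So, for any affine $l$,
\begin{equation}\label{eqn-parallel}
\mc L_{l,R'}(h_*)=-\frac1{12}\frac{\p l}{\p x}\int_0^1(x_2-x_1)^3\,dy,
\end{equation}
where $d\mu=dx\,dy$. If $R'$ is bounded by null chords, then $\mc L_{B,R'}(h_*)=0$. Applying this to gaps, and to the bands $R_j$ together with
\eqref{eqn-tangent}, we see that $\p l/\p x=0$ for any tangent function $l$. So $B$ is independent of $x$ on $R$.
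It is affine along a chord, and hence is affine on $R$.

Now write $R=\{x_1\leq x\leq x_2\}$ and set $R_\lambda=\{x_1\leq x\leq x_1+\lambda(x_2-x_1)\}$ for $0<\lambda<1$.
For $h=1$ and $h=y$, we have $\mc L_{B,R_\lambda}(h)=\lambda\mc L_{B,R}(h)=0$. By \eqref{eqn-parallel}, $\mc L_{B,R_\lambda}$ then vanishes on all affine functions.
So the chords bounding the $R_\lambda$ are null.
\end{proof}

\subsection{Three Identities}\label{sec-5.2}

From now on the two edges are not parallel. We may choose affine coordinates, and multiply $d\sigma$ and $d\mu$ by a common constant, so that
the edges lie on the positive axes, $d\sigma$ equals $dx$ and $dy$ on them, and $d\mu=dx\,dy$. We denote by $\gamma(s,t)$ the
segment from $(s,0)$ to $(0,t)$, and by $T(s,t)$ the triangle which it spans with the origin.

Fix $s,t>0$ and an affine function $l=C+Px/s+Qy/t$. Its values at the ends of $\gamma(s,t)$ are $B_0=C+P$ and $B_1=C+Q$. Set
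$$\Sigma=B_0+B_1,\qquad M_0=\frac{12}t-3B_0-B_1,\qquad M_1=\frac{12}s-B_0-3B_1,$$
and
$$\Lambda=M_0M_1+M_0Q+M_1P.$$
Consider a second segment $\gamma(\rho s,\tau t)$, where $\rho=1+a$, $\tau=1+b$ and $ab\geq0$. For affine $h$, set
$$I(h)=\int_s^{\rho s}h(x,0)\,dx+\int_t^{\tau t}h(0,y)\,dy-\int_{T(\rho s,\tau t)}lh\,d\mu+\int_{T(s,t)}lh\,d\mu.$$
Up to sign, this is $\mc L_l(h)$ on the band between the two segments. We have
\begin{gather*}
\int_{T(s,t)}l\,d\mu=\frac{st}6(3C+P+Q),\\
\int_{T(s,t)}lx\,d\mu=\frac{s^2t}{24}(4C+2P+Q),\qquad \int_{T(s,t)}ly\,d\mu=\frac{st^2}{24}(4C+P+2Q).
\end{gather*}
Set
$$G=\Sigma ab+\tau Pa^2+\rho Qb^2,\qquad h_*=1-\frac{2x}{(1+\rho)s}-\frac{2y}{(1+\tau)t}.$$
Expanding both sides, we find
\begin{equation}\label{eqn-identities}
\begin{aligned}
\frac{24}{s^2t}I(x)&=(1+\rho)\big[aM_0-\rho b\Sigma-(\rho\tau-1)aP\big]-\rho G,\\
\frac{24}{st^2}I(y)&=(1+\tau)\big[bM_1-\tau a\Sigma-(\rho\tau-1)bQ\big]-\tau G,\\
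\frac{12}{st}I(h_*)&=\frac{(\rho\tau-1)\,G}{(1+\rho)(1+\tau)}.
\end{aligned}
\end{equation}
Suppose that $\gamma(s,t)$ is null and that $B=l$ on the band. For $h=1-x/(\rho s)-y/(\tau t)$, Lemma \ref{lemma-cut} and \eqref{eqn-identities} give
\begin{equation}\label{eqn-second}
\mc L_B(h_+)=I(h)=\frac{st}{24}\big(M_0a^2-2\Sigma ab+M_1b^2\big)+O(|a|^3+|b|^3).
\end{equation}

In the next two lemmas, $\gamma(s,t)$ is a null chord in $R$ and $l$ is the tangent function from the side under consideration.

\begin{lemma}\label{lemma-gap}
Suppose that $\gamma(s,t)$ and $\gamma(\rho s,\tau t)$ bound a gap. Then $M_0+M_1>0$ and $(\rho\tau-1)\Lambda>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma-cut}, $I=0$. By \eqref{eqn-identities}, this means that $G$ and the two square brackets vanish.
If the same equations hold for a segment strictly between the two chords, then this segment is null by \eqref{eqn-second}. This cannot happen in a gap.

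If $b=0$, the equations are $P=\Sigma=M_0=0$, which do not involve $a$. So $b\neq0$, and similarly $a\neq0$.
With $K=\rho b/a>0$ and $K'=\tau a/b>0$, the equations become
\begin{equation}\label{eqn-gap}
\Sigma=-K'P-KQ,\qquad M_0=-P-K^2Q,\qquad M_1=-Q-K'^2P.
\end{equation}
If $P=0$, they involve only $K$. They then hold for all $(a',b')$ with $b'=Ka'/(1+a')$ and $a'$ between $0$ and $a$. So $P\neq0$, and similarly $Q\neq0$.

By \eqref{eqn-gap} and the definition of $M_0$ and $M_1$,
$$\frac{12}t=2\Sigma-(1+K^2)Q,\qquad\frac{12}s=2\Sigma-(1+K'^2)P.$$
If $\Sigma\leq0$, then $P,Q<0$, contrary to \eqref{eqn-gap}. So $\Sigma>0$. Applying \eqref{eqn-second} to chords in the gap close to $\gamma(s,t)$, we see
that the quadratic form there is nonnegative for $ab\geq0$. Hence $M_0M_1\geq\Sigma^2$. Since $KK'=\rho\tau$, the equations \eqref{eqn-gap} give
$$M_0M_1-\Sigma^2=(\rho\tau-1)^2PQ,\qquad\Lambda=(\rho^2\tau^2-1)PQ.$$
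Thus $PQ>0$, and $(\rho\tau-1)\Lambda>0$. As $\Sigma>0$, we have $P,Q<0$, and so $M_0,M_1>0$.
\end{proof}

\begin{lemma}\label{lemma-limit}
Suppose that $\gamma(s,t)$ is the limit from one side of null chords $\gamma((1+a_j)s,(1+b_j)t)$, and that $(a_j,b_j)/(a_j+b_j)\to(\alpha,\beta)$. Then,
\begin{gather}
(1+2\alpha)B_0+B_1=\frac{12\alpha}t,\qquad B_0+(1+2\beta)B_1=\frac{12\beta}s,\label{eqn-balance}\\
\Sigma\alpha\beta+P\alpha^2+Q\beta^2=0,\quad\text{that is,}\quad C=\frac{\alpha B_0+\beta B_1}{\alpha^2+\beta^2}.\label{eqn-C}
\end{gather}
Moreover, $\Lambda=0$, and there is a number $\lambda>0$ such that
\begin{equation}\label{eqn-rank}
(M_0,\Sigma,M_1)=\lambda(\beta^2,\alpha\beta,\alpha^2).
\end{equation}
\end{lemma}

\begin{proof}
The functional $\mc L_{B,R_j}$ vanishes on affine functions. We have $\mu(R_j)=O(\delta_j)$, and $h_*=O(\delta_j)$ on $R_j$.
So \eqref{eqn-tangent} gives $I(x),I(y)=o(\delta_j^2)$ and $I(h_*)=o(\delta_j^3)$. The last identity in \eqref{eqn-identities} yields \eqref{eqn-C}.
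The first two yield $\alpha M_0=\beta\Sigma$ and $\beta M_1=\alpha\Sigma$. Since $\alpha+\beta=1$, these equations are \eqref{eqn-balance}, and they imply
\eqref{eqn-rank} for some real $\lambda$. From \eqref{eqn-balance},
\begin{equation}\label{eqn-Sigma}
(1+2\alpha\beta)\Sigma=12\alpha\beta\Big(\frac1s+\frac1t\Big).
\end{equation}
As $0\leq\alpha\beta\leq1/4$, we get $M_0+M_1=12/s+12/t-4\Sigma>0$. So $\lambda>0$.
Finally, $\Lambda=\lambda(\Sigma\alpha\beta+P\alpha^2+Q\beta^2)=0$.
\end{proof}

\subsection{A System of Ordinary Differential Equations}\label{sec-5.3}

Given $s,t>0$ and $0<\beta<1$, set $\alpha=1-\beta$ and define $B_0$, $B_1$ and $C$ by \eqref{eqn-balance} and \eqref{eqn-C}.
Then $P=B_0-C$, $Q=B_1-C$ and $\Sigma$ are rational functions of $(s,t,\beta)$, and $\Sigma>0$ by \eqref{eqn-Sigma}. Consider the system
\begin{equation}\label{eqn-ODE}
\dot s=\alpha s,\qquad\dot t=\beta t,\qquad\dot\beta=\frac{\beta^2Q-\alpha^2P}{\Sigma},
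\end{equation}
where the dot denotes the derivative with respect to a parameter $\theta$.

\begin{lemma}\label{lemma-ODE}
Suppose that $(s,t,\beta)$ is a $C^1$ curve satisfying the first two equations in \eqref{eqn-ODE}. Then the third equation is equivalent to
\begin{equation}\label{eqn-develop}
\dot B_0=\alpha P,\qquad\dot B_1=\beta Q.
\end{equation}
If it holds, then $st\Sigma^2/(\alpha\beta)$ is constant, and $l=C+Px/s+Qy/t$ satisfies
\begin{equation}\label{eqn-ldot}
\dot l=\dot C\Big(1-\frac xs-\frac yt\Big),\qquad\dot C=-\frac{4\alpha\beta PQ}{(\alpha^2+\beta^2)\Sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{eqn-balance}, we get
\begin{align*}
(1+2\alpha)\dot B_0+\dot B_1+\beta(\Sigma+2\alpha B_0)&=-\dot\beta\Sigma/\alpha,\\
\dot B_0+(1+2\beta)\dot B_1+\alpha(\Sigma+2\beta B_1)&=\dot\beta\Sigma/\beta.
\end{align*}
These equations determine $\dot B_0$ and $\dot B_1$. If we insert \eqref{eqn-develop} and use \eqref{eqn-C}, $2B_0=\Sigma+P-Q$ and $2B_1=\Sigma-P+Q$, then
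the left-hand sides become $-(\beta^2Q-\alpha^2P)/\alpha$ and $(\beta^2Q-\alpha^2P)/\beta$. This proves the equivalence.

By \eqref{eqn-develop}, the derivatives of $P/s$ and $Q/t$ are $-\dot C/s$ and $-\dot C/t$. This gives the formula for $\dot l$.
By \eqref{eqn-C}, $2C=-P/\beta-Q/\alpha$. Differentiating the expression of $C$ in \eqref{eqn-C}, we obtain
\begin{align*}
(\alpha^2+\beta^2)\dot C&=\alpha^2P+\beta^2Q+\dot\beta\big(Q-P-2(\beta-\alpha)C\big)\\
&=\frac{(\beta^2Q-\alpha^2P)^2-(\beta^2Q+\alpha^2P)^2}{\alpha\beta\Sigma}=-\frac{4\alpha\beta PQ}\Sigma.
\end{align*}
Finally, $\alpha\beta\Sigma$ times the logarithmic derivative of $st\Sigma^2/(\alpha\beta)$ equals
$$-\alpha^2P-\beta^2Q+2\alpha\beta(\alpha P+\beta Q)-(\alpha-\beta)(\beta^2Q-\alpha^2P),$$
which is zero since $\alpha+\beta=1$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem-band}}

By Lemma \ref{lemma-parallel}, we may assume that the edges are not parallel.

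\medskip
{\it Step 1: There are no gaps.} Let $\gamma(s,t)$ be a null chord which meets $R^\circ$. Let $l^-$ be a tangent function from the side of the origin,
and $l^+$ be one from the other side. They have the same $B_0$ and $B_1$, and hence the same $M_0$ and $M_1$. We have
$$l^+-l^-=(C^+-C^-)\Big(1-\frac xs-\frac yt\Big).$$
Since $B\leq l^-$, the definition of $l^+$ and \eqref{eqn-tangent} show that $C^+\geq C^-$. By Lemmas \ref{lemma-gap} and \ref{lemma-limit}, $M_0+M_1>0$, and so
$$\Lambda^+-\Lambda^-=-(M_0+M_1)(C^+-C^-)\leq0.$$
The same lemmas give $\Lambda^+\geq0\geq\Lambda^-$, with a strict inequality on any side where there is a gap. So there is no gap next to $\gamma(s,t)$.
By assumption, $R$ itself is not a gap. Hence any gap would have a side which meets $R^\circ$. We conclude that there are no gaps.

\medskip
{\it Step 2: Regularity of the fibration.} By Step 1, the null chords in $R$ form a continuous curve $(s(\theta),t(\theta))$, where $\theta=\log(st)$ runs over a compact interval.
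In particular, $R$ is fibred. The functions $B_0$ and $B_1$ are continuous in $\theta$, since a finite, upper semicontinuous concave function on a segment is continuous.
Lemma \ref{lemma-limit} applies at each $\theta$. By \eqref{eqn-rank}, the limit direction is unique and is given by
\begin{equation}\label{eqn-direction}
(\alpha,\beta)=\frac{(M_1+\Sigma,\ M_0+\Sigma)}{M_0+M_1+2\Sigma},
\end{equation}
where the denominator is positive. The tangent function is then determined by \eqref{eqn-C}. Using \eqref{eqn-tangent}, we see that $(s,t,B_0,B_1)$ is
a $C^1$ solution of
$$\dot s=\alpha s,\qquad\dot t=\beta t,\qquad\dot B_0=\alpha(B_0-C),\qquad\dot B_1=\beta(B_1-C).$$
By \eqref{eqn-direction} and \eqref{eqn-C}, this is an autonomous system which is real analytic near the curve. So the solution is real analytic on the closed interval.
It follows that $\Phi$ is real analytic in $R^\circ$ and Lipschitz on $R$.

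\medskip
{\it Step 3: The two types.} Suppose that $\beta=0$ for some $\theta$. There, $B_0=-B_1=6/t$ by \eqref{eqn-balance}. The solution with these data has $t$, $B_0$ and $B_1$ constant.
So $B=B_0(1-2y/t)$ on $R$, and $R$ is of type (II). The case $\alpha=0$ is the same.

Otherwise, $0<\beta<1$ throughout, and \eqref{eqn-ODE} holds by Lemma \ref{lemma-ODE}. By \eqref{eqn-ldot}, the derivative of $PQ/(st)$ is $-\dot C(P+Q)/(st)$, which is a bounded
multiple of $PQ$. So either $PQ\equiv0$, or $PQ$ has no zeros. In the first case $\dot l=0$, and $R$ is of type (II). In the second case $\dot C\neq0$. Then
$D\Phi$ is a function of $\theta$ with nonvanishing derivative, and $R$ is of type (III). \qed

\section{A Persistence Theorem}\label{sec-6}

In this section, we construct a band on which the optimal destabilizing function is nowhere affine, and we show that nearby polygons have a piece of type (III).

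Consider the solution of \eqref{eqn-ODE} with the initial value
$$(s,t,\beta)=\Big(\frac37,\frac{18}{13},\frac14\Big)\quad\text{at }\theta=0.$$
At this point, $B_0=1$, $B_1=4$, $C=14/5$, $P=-9/5$ and $Q=6/5$. Fix $\theta_0>0$ such that $0<\beta<1$, $B_0,B_1>0$ and $PQ<0$ on $[0,\theta_0]$.
Let $R$ be the quadrilateral swept out by the segments $\gamma_\theta=\gamma(s(\theta),t(\theta))$ for $0\leq\theta\leq\theta_0$. Let $d\sigma$ be $dx$ and $dy$ on its two sides on the axes, and zero
on the other two sides. With $l_\theta=C+Px/s+Qy/t$, set
$$\Phi_R=\max_{0\leq\theta\leq\theta_0}(-l_\theta).$$
This is a Lipschitz convex function on $\R^2$.

\begin{lemma}\label{lemma-model}
The function $\Phi_R$ is the optimal destabilizing function of $R$. Its only flat through a point of $\gamma_\theta\cap R^\circ$ is $\gamma_\theta$.
\end{lemma}

\begin{proof}
By \eqref{eqn-ldot}, $\dot C>0$. So, at a point of $\gamma_\theta$, the maximum defining $\Phi_R$ is attained only at $\theta$. This gives the second assertion.
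It also shows that $B=-\Phi_R$ equals $(1-\lambda)B_0+\lambda B_1>0$ at the point $((1-\lambda)s,\lambda t)$. In these coordinates,
$d\mu=stJ\,d\lambda\,d\theta$, where $J=(1-\lambda)\alpha+\lambda\beta$. The equations \eqref{eqn-balance} state that
$$st\int_0^1(1-\lambda)BJ\,d\lambda=\dot s,\qquad st\int_0^1\lambda BJ\,d\lambda=\dot t.$$
Hence, for any convex $u$,
$$\int_RBu\,d\mu\leq\int_0^{\theta_0}\big(u(s,0)\dot s+u(0,t)\dot t\big)\,d\theta=\int_{\p R}u\,d\sigma,$$
with equality for $u=\Phi_R$. We conclude by Lemma \ref{lemma-Phi}.
\end{proof}

\begin{theorem}\label{theorem-persist}
Let $\Delta_k$ be convex polygons with positive measures $d\sigma_k$, converging to $R$ in the Hausdorff distance. Suppose that
\begin{enumerate}
\item[(1)] $\Delta_k$ has two edges on the axes, with $d\sigma_k=dx$ and $dy$, which converge to the corresponding sides of $R$;
\item[(2)] the total measure of the other edges tends to zero.
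\end{enumerate}
Then, for large $k$, there is a band $R_k\subset\Delta_k$ of type {\rm(III)}, and $\mu(R_k)\to\mu(R)$.
\end{theorem}

\begin{proof}
Let $\mc E_k$ and $\Phi_k$ be the functional and the minimizer for $\Delta_k$. We have $\mc E_k(\Phi_k)\leq\mc E_k(\Phi_R)\to\mc E(\Phi_R)$.
As in Lemma \ref{lemma-Phi}, the $\Phi_k$ are bounded in $L^2$ and uniformly bounded below, and any subsequential limit $\Psi$ satisfies
$\mc E(\Psi)\leq\mc E(\Phi_R)$. By Lemma \ref{lemma-model}, $\Phi_k\to\Phi_R$ locally uniformly in $R^\circ$.

Fix $0<\theta<\theta_0$ and $z\in\gamma_\theta\cap R^\circ$, and let $F_k$ be a flat of $\Phi_k$ through $z$. The corresponding supporting functions converge to $-l_\theta$.
If $z_k\in F_k$ converge to $z'$, then $\Phi_R=-l_\theta$ at the interior point $(z+z')/2$, and so $z'\in\gamma_\theta$. Thus $F_k$ lies in any given neighborhood of $\gamma_\theta$
for large $k$. By Theorem \ref{theorem-flat}, its extreme points lie on the two edges on the axes, close to the ends of $\gamma_\theta$.
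Both edges occur, since $z\in F_k$. By Lemma \ref{lemma-crease}, there are null chords of $\Delta_k$ which join these edges and converge to $\gamma_\theta$.

We apply this to $\theta=\delta$, $\theta_0/2$ and $\theta_0-\delta$, with $\delta>0$ small. By Theorem \ref{theorem-band}, the band between the first and the last of the three chords
is of type (II) or (III). For large $k$ it is not of type (II), because $\Phi_R$ is not affine on any open set. Now let $\delta\to0$ slowly as $k\to\infty$.
\end{proof}

\section{The Proof of Main Theorems}\label{sec-7}

In this section, we combine the preceding results.

\begin{proof}[Proof of Theorem \ref{theorem-1.1}]
The assertions on null chords are in Lemma \ref{lemma-chords}. Assign each vertex of $\Delta$ to the edge which follows it counterclockwise.
Then each null chord determines a pair of distinct edges. Represent the edges by $d$ points on a circle. Since null chords do not cross, the pairs which occur
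form a graph on these points without crossings. So there are at most $2d-3$ such pairs.

For each of these pairs, the null chords joining the two closed edges form a compact, totally ordered family. We cut $\Delta$ along its first and last members.
There are at most $4d-6$ cuts, and hence at most $4d-5$ pieces.

If no null chord meets the interior of a piece, then the piece is of type (I), by Theorem \ref{theorem-stable}. Suppose that a null chord meets the interior of a piece.
This chord lies in the band between the first and the last members of its family, and all cuts inside this band join the same two edges.
So the piece is a band bounded by two null chords. By Theorem \ref{theorem-band}, it is of type (II) or (III).
The function $\Phi$ is Lipschitz on each piece, and hence on $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-1.2}]
Let $R$ be as in Section \ref{sec-6}. If $i$ and $j$ are coprime positive integers, then the segment $\gamma(i/k,j/k)$ has lattice length $1/k$.
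Taking $i$ and $j$ to be distinct primes, we can approximate $\gamma_0$ and $\gamma_{\theta_0}$ by such segments as $k\to\infty$.
We obtain rational quadrilaterals converging to $R$, whose two slanted sides have lattice length $1/k$.

Each of them defines a projective toric surface. Take a toric resolution, and subtract from the pull-back of the polarization a small rational
exceptional divisor so as to make it ample. This replaces each singular corner by a chain of edges whose total Euclidean length and total lattice length
are as small as we please. The use of such corners to produce unstable surfaces goes back to \cite{D1}.
In this way we get Delzant polygons $\Delta_k$ with rational vertices which, with the lattice measure, satisfy the assumptions of Theorem \ref{theorem-persist}.

For large $k$, the polygon $\Delta_k$ contains a band of type (III) of area greater than $(1-\epsilon)\mu(\Delta_k)$. The null chords inside this band end at interior points of the two edges,
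so none of them is a cut in the proof above. Hence the band lies in a single piece, which is of type (III). A dilation makes $\Delta_k$ integral and
does not change the types of the pieces.

If the last assertion failed for infinitely many $k$, we could replace these $\Delta_k$ by polygons of K\"ahler classes within distance $1/k$ which have no such piece.
After translations, they would still satisfy the assumptions of Theorem \ref{theorem-persist}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary-1.3}]
Let $\Delta$ be as in Theorem \ref{theorem-1.2}. Its function $\Phi$ is not piecewise linear. For $n>2$, let $\Delta'$ be the simplex of $\mathbb{CP}^{n-2}$ and $A'$ be
the scalar curvature of the Fubini-Study metric. On $\Delta\times\Delta'$, Fubini's theorem gives
$$\mc L_{B+A'}(u)=\int_{\Delta'}\mc L_{B,\Delta}\big(u(\cdot,z')\big)\,dz'+\int_\Delta\mc L_{A',\Delta'}\big(u(z,\cdot)\big)\,dz\geq0$$
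for any convex $u$, with equality for $u=\Phi-A'$. By Lemma \ref{lemma-Phi}, $\Phi-A'$ is the optimal destabilizing function of the product.
The last assertion follows from Remark \ref{remark-Futaki}.
\end{proof}

\end{document}
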